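\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fD}{\mathfrak{D}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
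\numberwithin{equation}{section}
\newtheorem{theorem-main}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Discriminant Complements and Moments of $L$-Functions]{Homological Vanishing for Discriminant Complements and Moments of $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cohomology of discriminant complements with coefficients in large local systems. These spaces generalize colored configuration spaces. They parametrize the members with squarefree discriminant of a geometric family of $L$-functions over $\F_q(T)$.

In the first part (Sections~\ref{sec-disc} to~\ref{sec-van}), we prove a vanishing theorem in a linear range, directly in characteristic $p$. In the second part (Section~\ref{sec-app}), we deduce the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, for every family satisfying a tameness condition. Here $q$ is fixed, and large in terms of the numerical data of the family and the order of the moment. Examples are Dirichlet characters of any order, quadratic twists, and the family of all Weierstrass equations.
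\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the interest in the homology of Hurwitz spaces comes from arithmetic. Suppose that the homology of a sequence of varieties is known in a range of degrees growing linearly with the dimension, and that the Betti numbers grow at most exponentially. Then the trace formula counts the points over any sufficiently large finite field. Ellenberg, Venkatesh and Westerland applied this to the Cohen--Lenstra heuristics in \cite{EVW}. Tietz \cite{Tietz} extended their stability theorem to covers with branch points of several colors, and asked about other directions of stabilization and other base curves. Landesman and Levy have since proved stability in this generality and computed the stable homology (\cite{LL1}, \cite{LL2}).

With twisted coefficients, the same strategy reaches $L$-functions. The recipe of \cite{CFKRS} predicts all moments of a family of $L$-functions, and \cite{CFZ} extends it to ratios. For quadratic characters over $\F_q(T)$, analytic methods reach the fourth moment (\cite{Florea}). Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} reduced every moment of this family, for large fixed $q$, to a uniform stability theorem for braid groups. That theorem was proved by Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}, and Wang \cite{Wang} applied it to ratios. Further vanishing theorems for braid groups, with applications to character sums, are proved in \cite{ES} and \cite{Ma}.

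These arithmetic applications all take place on configuration spaces. They use the topology of braid groups, and a compactification with normal crossings which carries the result to characteristic $p$. Neither is available for a general geometric family in the sense of \cite{SST}. For the elliptic curves $y^2=x^3+f_1x+f_2$, for instance, the zeros of the discriminant cannot be moved independently.

In this paper, we prove a vanishing theorem which needs neither, and we obtain the moment conjecture for general families.

\subsection*{Configurations and discriminants}
Let $B=\mathbb{P}^1$ over $\F_q$, where $q$ is a power of an odd prime $p$. Fix positive integers $\xi_1,\ldots,\xi_t$ and integers $a_1,\ldots,a_t$, and put
\[
X_d=\bigoplus_{i=1}^t H^0(B,\cO(d\xi_i+a_i)).
\]
A \emph{family} consists of a squarefree polynomial $\Delta(f_1,\ldots,f_t)$, homogeneous for the weights $\xi_i$ and with coefficients depending on $B$, and of an irreducible pure local system $\cF$ on $\{\Delta\neq0\}$. The precise conditions are in Definition~\ref{def-family}. The \emph{discriminant complement} $U_d\subset X_d$ is the set of $f$ for which $\Delta(f)$ is squarefree. Examples are:
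\begin{enumerate}[(a)]
\item $\Delta=f_1\cdots f_t$, with $\cF$ a Kummer sheaf. For $a_i=0$, the quotient $U_d/\Gm^t$ is the configuration space of the sphere with the coloring $d\cdot\underline\xi$ used in \cite{Tietz}. This gives abelian covers and Dirichlet characters of any order.
\item The quadratic twists of a fixed non-isotrivial elliptic curve, for $p\geq5$.
\item The curves $y^2=x^3+f_1x+f_2$, with weights $(4,6)$, and their symmetric powers, for $p\geq5$.
\item The Jacobians of the curves $y^2=x^{2g+1}+f_1x^{2g-1}+\ldots+f_{2g}$, for $p>2g+1$.
\item The fields of degree $m$ defined by binary forms, for $p>m$.
\end{enumerate}

Each $f\in U_d(\F_q)$ defines a Galois representation of $\F_q(T)$. In the variable $x=q^{1/2-s}$, its $L$-function is a polynomial
\[
L(x)=\det(1-x\Fr_f\mid\cH),
\]
where $\cH$ is a local system on $U_d$ whose rank $N$ is linear in $d$. If $\overline L$ denotes the dual $L$-function, then $L(x)=w\,x^N\,\overline L(1/x)$, with \emph{root number} $w=\det(-\Fr_f)$.

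\subsection*{Homological vanishing and moments}
Write $\cH=\cH^0\oplus V$, where $\cH^0$ is the geometrically constant part, and let $n$ be the rank of $V$. Let $G_n$ be $\Sp_n$ if $\cF$ is orthogonal, $\Or_n$ if $\cF$ is symplectic, and $\GL_n$ otherwise. Each irreducible representation $\rho$ of $G_n$ gives a local system $\rho(V)$.

Let $\lambda$ be a highest weight of $\rho$. For $\Sp_n$ and $\Or_n$, the \emph{depth} of $\rho$ is the number of non-zero entries of $\lambda$. For $\GL_n$, it is the number of indices $l$ with $\lambda_l>\lambda_{n+1-l}$. We write $\|\rho\|_r$ for the sum of the $r$ largest among the numbers $|\lambda_l|$.

\begin{theorem-main}\label{thm-van}
There is a constant $C$, depending only on the numerical data of the family, such that for all large $d$,
\[
H^i(U_d;\rho(V))=0\qquad\text{whenever}\qquad \depth\rho\geq C\left(i+1+\|\rho\|_{C(i+1)}\right).
\]
\end{theorem-main}

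If the entries of $\lambda$ are bounded, the range is linear in the depth, and it is uniform over representations whose size is comparable to $d$.

To state the consequence for moments, let $\EE$ denote the expectation in the following model. The residues of $f$ modulo the squares of the places $v$ of $B$ are independent, and uniform subject to $\ord_v\Delta(f)\leq1$. A power of $w$ is either \emph{local}, in which case it depends only on finitely many of these residues, or it is not (Definition~\ref{def-local}). Fix $\kappa\geq1$ and an integer $\nu$ with $|\nu|\leq\kappa$. For $S\subset\{1,\ldots,\kappa\}$, define the Euler product
\[
Z_S=\EE\left[w^{\nu+|S|}\;\frac{\prod_{a\notin S}L(x_a)\prod_{a\in S}\overline L(1/x_a)}{\prod_{a=1}^\kappa L(y_a)\overline L(y_a')}\right]
\]
if $w^{\nu+|S|}$ is local, and put $Z_S=0$ otherwise. It continues meromorphically to $|x_a|=1$ by Lemma~\ref{lem-euler}.

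\begin{theorem-main}\label{thm-mom}
There are $C,\delta>0$, depending only on $\kappa$ and the numerical data of the family, with the following property. Let $q\geq C$, $|x_a|=1$, and $|y_a|,|y'_a|\leq\beta\leq\frac14$. Then, as $d\to\infty$,
\begin{multline*}
\frac1{|U_d(\F_q)|}\sum_{f\in U_d(\F_q)}w^\nu\prod_{a=1}^\kappa\frac{L(x_a)}{L(y_a)\overline L(y_a')}\\
=\sum_{S\subset\{1,\ldots,\kappa\}}Z_S\prod_{a\in S}x_a^N+O\left(C^d\left(q^{-\delta d}+\beta^{\delta d}\right)\right).
\end{multline*}
The poles of the summands on the right cancel, and the estimate is uniform in $x$, $y$, $y'$.
\end{theorem-main}

For $\beta=0$ and $q$ large, this is the moment conjecture of \cite{CFKRS} with error $O(q^{-\delta d/2})$. Moments of $|L|^2$ are included by the functional equation. For $\beta>0$, it is the ratios conjecture of \cite{CFZ} for denominators at distance $\gg1/\log q$ from the critical line.

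For comparison, \cite{DFL} treats the first moment for cubic characters, and \cite{BFKR} the first two moments for quadratic twists. For the family~(c) over $\mathbb{Q}$, conjectures are given in \cite{Young}; Corollary~\ref{cor-ell} proves a function field analogue. As in \cite{BDPW}, $q$ has to grow with $\kappa$. For quadratic characters, \cite{MPPRW} also covers representations with few long rows, which Theorem~\ref{thm-van} does not.

\subsection*{Fourier transforms in vanishing proofs}
Let $z$ be the generic point of $X_e$, with $e=d-2k$. Rescaling $z$ by the squares of forms of degree $k$ produces a $k$-dimensional projective family in the boundary of $U_d$. By a Lefschetz theorem, this family detects $H^i(U_d;\rho(V))$ for $i\leq k$. Near it, $V$ differs from the corresponding local system $V'$ on $U_e$ by a piece of rank $O(k)$. A non-zero class therefore forces some representation $\mu(V')$, almost as deep as $\rho$, to occur in a cohomology group that examines $z$ at only a few points of $B$ at a time.

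We measure this last property by the support of a Fourier transform and call the resulting invariant the \emph{level} (Definition~\ref{def-level}). The contradiction comes from the following result.

\begin{theorem-main}\label{thm-level}
Let $e$ be large and $e\geq C(r+1)$. If an irreducible constituent of the local system $\mu(V)$ on $U_e$ has level at most $r$, then $\depth\mu\leq2r+2$.
\end{theorem-main}

Several of our tools are borrowed. The Lefschetz theorem is a sheaf-theoretic form of the connectivity theorems in \cite{FL}. The determination of monodromy by moments follows Katz \cite{KatzMMP}. The proof of Theorem~\ref{thm-level} uses the Hoeffding decomposition from probability. The passage from vanishing to moments by means of a Weyl denominator is due to Sawin \cite{Sawin} and to \cite{BDPW}.

\section{Discriminant complements}\label{sec-disc}

We fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb{C}$. Sheaves are $\Ql$-sheaves. Unless traces of Frobenius are involved, we work over $\overline\F_q$.

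\begin{definition}\label{def-family}
Let $E$ be the total space of $\bigoplus_i\cO(a_i)$ over $B$, with $\Gm$ acting on the $i$-th summand with weight $\xi_i$. A \emph{family} consists of a reduced divisor $\{\Delta=0\}\subset E$, with $\Delta$ homogeneous of weight $D>0$, and of a $\Gm$-equivariant lisse sheaf $\cF$ on its complement $\Omega$, such that
\begin{enumerate}[(i)]
\item $\cF$ is pure of weight zero and geometrically irreducible,
\item $\cF$ is ramified along some component of $\{\Delta=0\}$ which dominates $B$, and
\item the geometric monodromy group of a reduction of $\cF$ modulo $\ell$ has order prime to $p$.
\end{enumerate}
Its \emph{numerical data} are the $\xi_i$, the $a_i$, the degrees of $\Delta$, and the rank $\varrho$ of $\cF$.
\end{definition}

Condition~(iii) implies that $\cF$ is tame. For a family obtained by reduction from characteristic zero, it excludes only finitely many $p$. Families parametrized by a projective space correspond to $\xi_i=1$. If $\cF$ is geometrically self-dual, we twist it by a constant so that it becomes self-dual. This only rotates the variable $x$.

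The letter $C$ denotes constants depending only on the numerical data and, in Section~\ref{sec-app}, on $\kappa$. The meaning of ``$d$ large'' and the constants implied by $O(\cdot)$ may depend on the family and on $\kappa$.

\subsection*{The local system}
Put $d_-=\min_i(d\xi_i+a_i)$. Reduction of $X_d$ modulo an effective divisor of degree at most $d_-$ is surjective.

A tuple $f\in X_d$ defines a section of $[E/\Gm]\to B$. Pulling back the direct image of $\cF$ under $\Omega\subset E$, we obtain a sheaf $\cG$ on $X_d\times B$ whose stalk at $(f,v)$ depends only on $f(v)$. For a form $s$ of degree $k$, let $s\cdot f=(s^{\xi_i}f_i)_i\in X_{d+k}$. Then $\Delta(s\cdot f)=s^D\Delta(f)$, and $\cG_{s\cdot f}=\cG_f$ away from the zeros of $s$.

In the bundle of $1$-jets of tuples over $B$, let $\mathcal{J}$ be the closed set where $\Delta$ vanishes to order at least two. Since $\Delta$ is reduced, $\mathcal{J}$ has pure codimension two. Hence $U_d$ is the complement of a hypersurface in $X_d$ for $d$ large. We denote the inclusion by $j$. Let $\fn\subset B$ be the finite set of points whose fiber contains a component of $\mathcal{J}$. It does not depend on $d$.

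\begin{lemma}\label{lem-H}
For $d$ large, $R\pr_*\cG$ is concentrated in degree one over $U_d$. The sheaf $\cH=R^1\pr_*\cG(1/2)$ is lisse, $\Gm$-equivariant and pure of weight zero. Its rank is $N=cd+c'$ with $1\leq c\leq D\varrho$, and the dual family gives the dual sheaf.
\end{lemma}

\begin{proof}
The zeros of $\Delta(f)$ form a finite \'etale cover of $U_d$, along which $\cG$ is a tame middle extension. So all $R^i\pr_*\cG$ are lisse. The evaluation map has geometrically irreducible fibers, so $\cG$ is generically irreducible. If $\pr_*\cG$ were non-zero, $\cG$ would be constant on the fibers of $\pr$, contradicting~(ii). The rest follows from duality, \cite[3.2.3]{Weil2}, and the Grothendieck--Ogg--Shafarevich formula.
\end{proof}

We write $\cH^{\otimes b}$ for any tensor product of $b$ factors, each of which is $\cH$ or its dual, and we use the same convention for other sheaves. With $\cG^{\boxtimes b}$ the corresponding sheaf on $X_d\times B^b$, we have
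\begin{equation}\label{eq-kunneth}
Rj_*(\cL\otimes\cH^{\otimes b})=R\pr_*Rj_*(\cL\otimes\cG^{\boxtimes b})[b]
\end{equation}
for every lisse sheaf $\cL$ on $U_d$.

\subsection*{Local structure}
For $g>0$, let $X_d^{(g)}$ be the scheme of pairs $(f,\fd)$, where $\fd$ is an effective divisor of degree $g$ such that $\dv\Delta(f)-\fd$ is effective and disjoint from $\fd$. This condition depends only on $f$ modulo $2\fd$. Let $M_{g,b}$ be the scheme of triples
\[
\left(\fd,\;(v_1,\ldots,v_b),\;f\bmod(2\fd+v_1+\ldots+v_b)\right)
\]
satisfying it, and let $M_{g,b}^\circ$ be the open set where $\fd$ is reduced.

\begin{lemma}\label{lem-local}
Let $2g+b\leq d_-$.
\begin{enumerate}[(i)]
\item The map $X_d^{(g)}\to X_d$ is \'etale, and $X_d^{(g)}\times B^b\to M_{g,b}$ is a bundle of affine spaces along which $\cG^{\boxtimes b}$ is pulled back.
\item Near a point where $\dv\Delta(f)-\fd$ is reduced, the preimages of $U_d$ and $M^\circ_{g,b}$ agree.
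\item Suppose that $\fd=\fd'+\fd''$, where $\fd''$ is disjoint from $\fd'$ and the $v_l$. Near such a point, $M_{g,b}$ is \'etale locally $M_{g',b}\times M_{g'',0}$, compatibly with the open subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
Addition of disjoint divisors is \'etale. This gives the first assertion, and together with the Chinese remainder theorem it gives~(iii). The rest of~(i) holds because reduction modulo $2\fd+\sum v_l$ is a linear surjection. Part~(ii) holds because being reduced is an open condition.
\end{proof}

\section{Connectivity analysis}\label{sec-conn}

Let $M$ be a $\Gm$-equivariant lisse sheaf on $U_d$, and put $K=Rj_*M$. Let $d=e+2k$, and let $z$ be a geometric point of $X_e$. We consider
\[
h\colon\mathbb{A}^{k+1}=H^0(B,\cO(k))\to X_d,\qquad s\mapsto s^2\cdot z.
\]
Away from the origin, $h^*K$ descends to $\mathbb{P}^k=\Sym^kB$. We denote its pullback to $B^k$ by $K_z$.

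\begin{lemma}\label{lem-lef}
If $H^i(U_d;M)\neq0$ and $i\leq k$, then $H^{i'}(B^k;K_z)\neq0$ for some $i'\leq i$. If $z$ lies over the generic point $\eta$ of $X_e$, the trivial representation of the Galois group of $\eta$ is a constituent of $H^*(B^k;K_z)$.
\end{lemma}

\begin{proof}
The action of $\Gm$ contracts $X_d$ and $\mathbb{A}^{k+1}$ to their origins. Therefore
\[
H^*(U_d;M)=H^*(X_d;K)=H^*(K_0)=H^*(\mathbb{A}^{k+1};h^*K).
\]
The complex $K$ lies in perverse degrees $\geq\dim X_d$. The map $h$ is the composite of its graph, which is cut out by $\dim X_d$ equations, and a smooth projection of relative dimension $k+1$. Restriction to the zero set of one function lowers perverse degrees by at most one (\cite[4.1.10]{BBD}). Hence $h^*K$ lies in perverse degrees $\geq k+1$, and its local cohomology at the origin vanishes in degrees $\leq k$.

It follows that $H^i(U_d;M)$ injects into $H^i(\mathbb{A}^{k+1}\setminus0;h^*K)$. For generic $z$, the image consists of Galois invariants, because $h$ is defined over $\eta$. We conclude with the Leray spectral sequence over $\mathbb{P}^k$ and the transfer for $B^k\to\mathbb{P}^k$.
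\end{proof}

As a first application, we treat sheaves of rank one. This will take care of root numbers.

\begin{definition}\label{def-local}
A lisse sheaf of rank one on $U_d$ is \emph{local} if it extends to a lisse sheaf on the open set of all $f$ with $\ord_v\Delta(f)\leq1$ for $v\in\fn$. We call $w^\nu$ local if $(\det\cH)^\nu$ is.
\end{definition}

If a local sheaf has finite geometric order prime to $p$, it is constant on the affine spaces of tuples with given residue modulo $2\fn$. Its trace function then depends only on this residue.

\begin{proposition}\label{prop-rankone}
Let $\cL$ be a $\Gm$-equivariant lisse sheaf of rank one on $U_d$, of finite order prime to $p$, which is not local. If $d\geq C(i+b+1)$, then $H^i(U_d;\cL\otimes\cH^{\otimes b})=0$.
\end{proposition}

\begin{proof}
By purity, there is a component $\mathcal{J}_0$ of $\mathcal{J}$, dominating $B$, such that the tuples having a jet in $\mathcal{J}_0$ form a divisor along which $\cL$ is ramified. As $\mathcal{J}_0$ is closed and $\Gm$-stable, it contains the zero jet at every point of $B$.

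Put $k=i$ and $m=2i+2b+1$. Take $z=s_0^2\cdot z_1$, where $z_1\in U_{d-2k-2m}$ and $s_0$ has $m$ simple zeros. By Lemma~\ref{lem-lef} and~\eqref{eq-kunneth}, it suffices to show that the stalk of $Rj_*(\cL\otimes\cG^{\boxtimes b})$ at each point $(s^2\cdot z,v_1,\ldots,v_b)$ with $s\neq0$ vanishes in degrees $\leq i+b$.

At least $i+b+1$ zeros of $s_0$ differ from the zeros of $s$ and from the $v_l$. By Lemma~\ref{lem-local}, a neighborhood of our point maps smoothly to a product with one factor $M_{g'',0}$ for each of these zeros. There is one further factor, from which $\cG^{\boxtimes b}$ is pulled back. On the strict henselization, the Kummer sheaf $\cL$ is an external product.

At each of the chosen zeros, the jet of $s^2\cdot z$ is zero and so lies in $\mathcal{J}_0$. The tuples with a jet in $\mathcal{J}_0$ near this zero form a branch of the divisor above, pulled back from the corresponding factor. So $\cL$ is non-trivial on this factor, whose contribution therefore lies in degrees $\geq1$. Smooth base change and the K\"unneth formula finish the proof.
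\end{proof}

\section{Levels of local systems}\label{sec-level}

In this section, we work on $X_e$, with generic point $\eta$. Let $\Sigma_r\subset X_e^\vee$ be the set of linear forms which, for some effective divisor of degree $r$, vanish on all tuples divisible by that divisor. It is a closed cone, and $\Sigma_r+\Sigma_{r'}\subset\Sigma_{r+r'}$.

We consider representations of the Galois group of $\eta$ which come from lisse sheaves on dense open sets. An irreducible one $A$ has a middle extension $\IC(A)$ to $X_e$.

\begin{definition}\label{def-level}
A representation has \emph{level at most $r$} if, for each irreducible constituent $A$, the Fourier--Deligne transform of $\IC(A)$ is supported on $\Sigma_r$. A complex of representations has level at most $r$ if its cohomology does.
\end{definition}

\begin{lemma}\label{lem-level}
\begin{enumerate}[(i)]
\item Level at most $r$ is preserved by cones, direct summands and duals. Levels are subadditive under tensor products.
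\item Let $P$ be a variety carrying a family of effective divisors of degree $r\leq e_-$ on $B$. Let $\mathcal{B}$ be a constructible complex on $P\times X_e$ which is pulled back from the bundle of tuples modulo these divisors. Then $R\Gamma_c(P_{\bar\eta};\mathcal{B})$ has level at most $r$. In particular, $\cH$ has level at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the properties of the Fourier transform from \cite[\S1]{Laumon}. It is an equivalence and is exact for the perverse $t$-structure. So if the transform of a complex is supported on $\Sigma_r$, the same holds for all its simple perverse constituents, and its generic stalk has level at most $r$.

The transform commutes with duality up to sign, and it turns tensor products into convolutions. This gives~(i). In~(ii), the transform of $\mathcal{B}$ relative to $P$ is supported on the annihilator of the tuples divisible by the divisor, and the transform commutes with $R\pr_!$.
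\end{proof}

\subsection*{Traces as sums of independent variables}
Fix a large $e$. Let $\F$ run through the finite extensions of $\F_q$. In the rest of this section, asymptotic notation refers to $|\F|\to\infty$. For $v\in B(\F)$ and uniform $z\in X_e(\F)$, let $\bar t_v$ be the mean of $\tr(\cG_{z,v})$, and put
\[
\theta_v(z)=-|\F|^{-1/2}\left(\tr(\cG_{z,v})-\bar t_v\right),\qquad\theta=\sum_{v\in B(\F)}\theta_v.
\]
The variables $\theta_v$ have mean zero and size $O(|\F|^{-1/2})$, and any $e_-$ of them are independent.

By conditions (i) and (ii), $\cF$ has no coinvariants on a general fiber of $\Omega\to B$. So $\bar t_v=O(|\F|^{-1/2})$ outside a fixed finite set. The orthogonality relations for $\cF$ now show that the mean of $\sum|\theta_v|^2$ tends to $1$. The mean of $\sum\theta_v^2$ tends to $1$ if $\cF$ is self-dual, and to $0$ otherwise.

On $U_e(\F)$, the function $\theta$ differs from $\tr V$ by a constant. Both have mean $o(1)$ there, so
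\begin{equation}\label{eq-theta}
\theta=\tr V+o(1)\quad\text{on }U_e(\F).
\end{equation}
Equivalently, $\tr\cH^0=-|\F|^{-1/2}\sum\bar t_v+o(1)$. The right side does not depend on $e$, so neither does the rank of $\cH^0$. Thus the rank of $V$ is $n=ce+c''$.

\begin{proposition}\label{prop-mono}
For $e$ large, the geometric monodromy group of $V$ contains the derived group of $G_n$.
\end{proposition}

\begin{proof}
In the expansion of the mean of $|\theta|^8$, only the pairings of the eight factors survive in the limit. So this mean tends to $105$ in the self-dual case and to $24$ otherwise. By~\eqref{eq-theta} and \cite{Weil2}, these numbers bound the dimension of the geometric endomorphism algebra of the fourth tensor power of $V$. They are the corresponding dimensions for $G_n$. For $n>8$, a reductive subgroup of $G_n$ with the same eighth moment as $G_n$ contains the derived group, by \cite[Thm.~1.4]{GT}.
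\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-level}]
Put $m=r+1$. We may assume that $e_-$ and $n$ exceed $4m$. Suppose that $\depth\mu\geq2m+1$ and that a constituent $A_0$ of $\mu(V)$ has level at most $r$. Then $\End(A_0)$ has level at most $2r$.

For $l=1,\ldots,m$, consider the roots $\epsilon_l-\epsilon_{n+1-l}$ of $\GL_n$, the roots $2\epsilon_l$ of $\Sp_n$, or the roots $\epsilon_{2l-1}+\epsilon_{2l}$ of $\Or_n$. They define $m$ commuting copies of $\mathfrak{sl}_2$, and each pairs positively with a highest weight of $A_0$. The product of the $m$ lowering operators is therefore a non-zero element of $\End(A_0)$. It lies in the image of the $m$-th tensor power of the derived Lie algebra, and its weight has $\ell^1$-norm $2m$.

By Proposition~\ref{prop-mono}, $\End(A_0)$ thus contains an irreducible constituent $A$ of $(V\otimes V^\vee)^{\otimes m}$ which occurs in no tensor product of fewer than $2m$ factors $V$ or $V^\vee$. Since $n>4m$, these tensor products decompose in the same way under $G_n$ and under its derived group. In particular, $A$ is a representation of $G_n$, and so is pure of weight zero.

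Let $\chi$ be the trace function of $\IC(A)$ on $X_e(\F)$, normalized to equal $\tr A$ on $U_e(\F)$. Its Fourier transform is supported on $\Sigma_{2r}$. Put
\[
W=\sum_{v_1,\ldots,v_{2m}\text{ distinct}}\theta_{v_1}\cdots\theta_{v_m}\bar\theta_{v_{m+1}}\cdots\bar\theta_{v_{2m}}.
\]
We compute the inner product $\langle\chi,W\rangle$ on $X_e(\F)$ in two ways.

Each $\theta_v$ is a function of $z(v)$ with mean zero. So the Fourier transform of $W$ is supported on forms $\sum_l\phi_l(z(v_l))$ with all $2m$ linear forms $\phi_l$ non-zero. A divisor of degree $2r$ misses some $v_l$. By interpolation, there is a tuple which is divisible by that divisor, vanishes at the other $v_{l'}$, and has $\phi_l(z(v_l))\neq0$. Hence none of these forms lies in $\Sigma_{2r}$, and $\langle\chi,W\rangle=0$.

On the other hand, inclusion--exclusion expresses $W$ as a polynomial in the power sums $\sum_v\theta_v^a\bar\theta_v^b$. Those with $a+b\geq3$ are $o(1)$. Those with $a+b=2$ are bounded and have variance $o(1)$. By~\eqref{eq-theta}, we get
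\[
W=|\tr V|^{2m}+Q(\tr V,\overline{\tr V})+o(1)\quad\text{in }L^2(U_e(\F)),
\]
where $Q$ has degree less than $2m$ and bounded coefficients. Outside $U_e$, the $L^2$-mass of $\chi$ is $o(1)$, by purity and the support condition for a middle extension. The $L^2$-norm of $W$ is bounded, by independence. The orthogonality relations now show that $\langle\chi,W\rangle$ tends to the multiplicity of $A$ in $(V\otimes V^\vee)^{\otimes m}$. This multiplicity is positive, a contradiction.
\end{proof}

\section{Homological vanishing for discriminant complements}\label{sec-van}

Let $d=e+2k$ with $k\geq1$ and $e$ large. We write $\cH,V$ for the local systems on $U_d$, and $\cH',V'$ for those on $U_e$. The ranks of $V$ and $V'$ differ by $2ck$. Let $z$ be the generic point $\eta$ of $X_e$.

\subsection*{Strata and their neighborhoods}
Choose a coordinate on $B$. We stratify $B^k_\eta$ by recording which points coincide, which equal $\infty$, and which are zeros of $\Delta(z)$. Each stratum $Y$ is smooth and affine over $\eta$. On it, we normalize the form $s$ to be a monic polynomial, so that $s^2\cdot z$ defines a map $Y\to X_d$.

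The stratum $Y$ is the generic fiber of a scheme $\mathcal{Y}$ which is smooth over $X_e$. This scheme parametrizes distinct points $u_l$, each constrained to be finite or to be $\infty$, together with a tuple $z\in X_e$ with prescribed orders $\ord_{u_l}\Delta(z)\in\{0,1\}$. It is a bundle of affine spaces over the scheme which remembers only the $u_l$ and $z$ modulo $\sum2u_l$. We call a lisse sheaf on $Y$ \emph{elementary} if it is pulled back from that scheme. The map on fundamental groups is surjective on each component, so subquotients of elementary sheaves are elementary.

Let $Y^h$ be the henselization of $Y\times X_d$ along the graph of $Y\to X_d$, and let $j\colon U^h\to Y^h$ be the inclusion of the preimage of $U_d$. The sheaves $V$ and $V'$ and all elementary sheaves can be pulled back to $U^h$.

\begin{lemma}\label{lem-filt}
On $U^h$, there are lisse subsheaves $V_1\subset V_2\subset V$ such that $V_1$ is elementary and $V_2/V_1\cong V'$. In the self-dual case, the form on $V_2$ is pulled back from $V'$.
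\end{lemma}

\begin{proof}
Let $\cG_!$ be the restriction of $\cG$ to $\{\ord_v\Delta(f)\leq1\}$, extended by zero. Let $\cV$ be the sheaf on $B^k_\eta$ obtained by pulling back $R^1\pr_*\cG_!$. Over $s^2\cdot z$, the sheaf $\cG_!$ is $\cG_z$ with its stalks at the points $u_l$ replaced by zero. This gives an exact sequence
\[
0\to I\to\cV\to\cH'\to0,\qquad I=\bigoplus_l\cG_{z,u_l},
\]
and $I$ is elementary on each stratum. Let $\cV'\subset\cV$ be the preimage of $V'$.

Specialization maps $\cV$ to the pullback of $j_*\cH=\cH^0\oplus j_*V$. On the open stratum, neither $I$ nor $V'$ has a constant quotient. So the component $\cV'\to\cH^0$ vanishes there. Its target is constant, so it vanishes everywhere.

On $Y$, the sheaf $\cV'$ is lisse. Sections over $Y$ extend uniquely to $Y^h$ by \cite{Gabber}, and we obtain a map $\alpha\colon\cV'\to V$ of lisse sheaves on $U^h$. The dual family gives a similar map. Cup products commute with specialization, so these two maps pull the pairing of $V$ with its dual back to the pairing of $V'$ with its dual. In particular, $\ker\alpha\subset I$.

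Put $V_1=\alpha(I)$ and $V_2=\alpha(\cV')$. As $Y^h$ is regular, $\pi_1(U^h)\to\pi_1(Y)$ is surjective on each component. Hence the quotient $V_1$ of $I$ is elementary.
\end{proof}

In the self-dual case, $V_1$ is isotropic, and we let $V''$ be the orthogonal complement of $V'$ in $V_1^\perp/V_1$. Otherwise, we put $V''=V/V_2$. In both cases, $V''$ has rank at most $2ck$. For a lisse sheaf $M$ on $U^h$, define the complex of Galois representations
\[
\Theta(M)=R\Gamma_c\left(Y_{\bar\eta};(Rj_*M)|_Y\right).
\]
The functor $\Theta$ takes short exact sequences to triangles, and representations of the Galois group of $\eta$ can be pulled out of it as tensor factors.

\begin{lemma}\label{lem-small}
Let $r=2(2D+1)k+b\leq e_-$, and let $\mathcal{E}$ be elementary. Then $\Theta(V''^{\otimes b}\otimes\mathcal{E})$ has level at most $r$.
\end{lemma}

\begin{proof}
The sheaf $V''$ is obtained from $V$, $V'$, $V_1$ and $V_1^\vee$ by taking cones, and similarly for its dual. So $V''^{\otimes b}\otimes\mathcal{E}$ is obtained by cones and direct summands from sheaves $\cH^{\otimes b_1}\otimes\cH'^{\otimes b_2}\otimes\mathcal{E}'$, with $b_1+b_2\leq b$ and $\mathcal{E}'$ elementary. By Lemma~\ref{lem-level}, it suffices to show that $\Theta(\cH^{\otimes b_1}\otimes\mathcal{E}')$ has level at most $2(2D+1)k+b_1$.

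On $\mathcal{Y}$, let $\fd$ be the part of $\dv\Delta(s^2\cdot z)$ supported at the $u_l$. It depends only on the $u_l$, and its degree is $g\leq(2D+1)k$. Consider the map
\[
\mathcal{Y}\times B^{b_1}\to M_{g,b_1},\qquad(u,z,v)\mapsto\Big(\fd,\;v,\;s^2\cdot z\bmod\big(2\fd+\textstyle\sum v_l\big)\Big).
\]
Take the derived direct image of $\cG^{\boxtimes b_1}$ from $M^\circ_{g,b_1}$ to $M_{g,b_1}$. Let $\mathcal{B}$ be its pullback under this map, tensored with $\mathcal{E}'$. By Lemma~\ref{lem-local}, smooth base change and~\eqref{eq-kunneth},
\[
\Theta(\cH^{\otimes b_1}\otimes\mathcal{E}')=R\Gamma_c(Y_{\bar\eta}\times B^{b_1};\mathcal{B})[b_1].
\]
The conditions defining $\mathcal{Y}$, the map above, and $\mathcal{E}'$ all depend on $z$ only modulo $2\fd+\sum v_l$. We extend $\mathcal{B}$ by zero to all $z\in X_e$ and apply Lemma~\ref{lem-level}(ii), with $P$ the space of pairs $(u,v)$.
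\end{proof}

\subsection*{The proof}

\begin{proof}[Proof of Theorem~\ref{thm-van}]
Put
\[
k=i+1,\qquad b=\|\rho\|_{2ck}+2ck,\qquad r=2(2D+1)k+b.
\]
We have $\depth\rho\leq n\leq2cd$ for $d$ large. So if the constant in the theorem is large enough, then $e=d-2k\geq d/2$, the conditions on $r$ in Lemma~\ref{lem-small} and Theorem~\ref{thm-level} hold, and
\begin{equation}\label{eq-depth}
\depth\rho-2ck>2r+2.
\end{equation}

Suppose that $H^i(U_d;\rho(V))\neq0$. By Lemma~\ref{lem-lef}, there is a stratum $Y$ for which the trivial representation is a constituent of the cohomology of $\Theta(\rho(V))$. By Lemma~\ref{lem-filt}, the sheaf $\rho(V)$ on $U^h$ has a filtration with graded pieces
\[
\mu(V')\otimes\sigma(V'')\otimes\tau(V_1).
\]
Here $\mu\boxtimes\sigma\boxtimes\tau$ runs through the constituents of the restriction of $\rho$ to the product of the classical groups of $V'$ and $V''$ with $\GL(V_1)$.

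The highest weight of $\mu$ interlaces that of $\rho$ by the classical branching rules. Hence $\depth\mu\geq\depth\rho-2ck$. The weights of $\sigma$ have $\ell^1$-norm at most $\|\rho\|_{2ck}$. Allowing for a twist by the determinant in the orthogonal case, $\sigma(V'')$ is thus a summand of a tensor product of at most $b$ copies of $V''$ and its dual. By Lemma~\ref{lem-small}, $\Theta(\sigma(V'')\otimes\tau(V_1))$ has level at most $r$.

For one of the pieces, the trivial representation is therefore a constituent of $A\otimes A'$, where $A$ is an irreducible constituent of $\mu(V')$ and $A'$ is irreducible of level at most $r$. In characteristic zero, this tensor product is semisimple. So $A$ is dual to $A'$ and has level at most $r$. Theorem~\ref{thm-level} gives $\depth\mu\leq2r+2$, which contradicts~\eqref{eq-depth}.
\end{proof}

\section{Application}\label{sec-app}

\subsection*{Betti numbers}
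Although $\cF$ is tame, $\cH$ can be wildly ramified, since wild inertia may permute the zeros of $\Delta(f)$. We show that this accounts for all of its wild ramification.

Vidal \cite{Vidal1} attaches to a normal connected variety a set of \emph{wild elements} of its fundamental group. They have $p$-power order in each finite quotient and are preserved by powers and by morphisms. For a curve, they include the wild inertia groups at infinity. Call two virtual constructible sheaves \emph{equivalent} if, on the strata of some stratification, the Brauer characters of their reductions agree on wild elements. Equivalence is preserved by direct images with compact support (\cite[Thm.~0.1]{Vidal2}). In particular, equivalent sheaves have the same Euler characteristic.

\begin{lemma}\label{lem-betti}
The sheaf $\det\cH$ has finite geometric order prime to $p$. For every integer $\nu$ and every $b\geq0$, the sum of the Betti numbers of $U_d$ with coefficients in
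\[
M=(\det\cH)^\nu\otimes(\Lambda^\bullet\cH)^{\otimes\kappa}\otimes\Sym^b\left((\cH\oplus\cH^\vee)^{\oplus\kappa}\right)
\]
is at most $C^{d+b}$.
\end{lemma}

\begin{proof}
Let $\Delta_l$ be the geometric components of $\Delta$, let $\varrho_l$ be the drop in the rank of $\cG$ along $\Delta_l$, and let $\mathcal{P}_l$ be the permutation sheaf on the zeros of $\Delta_l(f)$. By condition~(iii), $\cG$ is equivalent on $U_d\times B$ to a combination of constant sheaves on these divisors and on the whole space. Hence both $\cH$ and $\cH^\vee$ are equivalent to $\sum_l\varrho_l[\mathcal{P}_l]-2\varrho[\Ql]$.

As $p$ is odd, wild elements act trivially on $\det\cH$. This sheaf has finite geometric order by \cite[1.3.4]{Weil2}. Its $p$-primary part is unramified on the completion of every line, and is therefore trivial.

Let $U^{(m)}$ be the intersection of $U_d$ with a general affine subspace of dimension $m$. By the weak Lefschetz theorem \cite[Cor.~3.4.1]{KatzACT} and Artin vanishing,
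\[
\dim H^m(U_d;M)\leq|\chi(U^{(m)};M)|+|\chi(U^{(m-1)};M)|.
\]
The sheaf $M$ is equivalent to a combination, with total coefficient at most $C^{d+b}$, of tensor products of boundedly many sheaves $\Lambda^a\mathcal{P}_l$ and $\Sym^{b'}\mathcal{P}_l$ with $\sum b'\leq b$. Signs are trivial on wild elements. So it remains to bound the Euler characteristic of the cover of $U^{(m)}$ which parametrizes boundedly many effective divisors supported on the zeros of the $\Delta_l(f)$. Some of these divisors are reduced, and the others have total degree at most $b$.

We split this cover according to the behavior at $\infty$ and the multiplicities, which gives at most $C^{d+b}$ pieces. On each piece, a divisor is given by a chain of monic polynomials, each dividing the previous one and the first dividing $\Delta_l(f)$. We use the cofactors as further variables, and express that $\Delta(f)$ is squarefree by a B\'ezout identity with a unique solution. The piece is then defined by $O(d+b)$ equations of bounded degree in $O(d+b)$ variables. By \cite[Thm.~5.27]{AS}, a variety defined by $r$ equations of degree at most $g$ in $a$ variables satisfies $|\chi_c|\leq2^r\binom{a+r}{r}(1+g)^a$. The lemma follows.
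\end{proof}

Let $M'$ be a summand of such a sheaf $M$. If the cohomology of its dual vanishes in degrees $\leq i$, then duality and \cite{Weil2} give
\begin{equation}\label{eq-trace}
\Big|\sum_{f\in U_d(\F_q)}\tr(\Fr_f\mid M')\Big|\leq C^{d+b}\,q^{\dim X_d-i/2}.
\end{equation}

\subsection*{Diagonal terms}

\begin{lemma}\label{lem-sieve}
There is $\delta_0>0$, depending only on the numerical data, with the following property. Let $q\geq C$ and let $d$ be large. Then $|U_d(\F_q)|\gg q^{\dim X_d}$. If $|\varphi|\leq1$, and $\varphi(f)$ depends only on $f$ modulo $2\mathfrak{m}$ for a divisor $\mathfrak{m}$ of degree at most $d/8$, then the average of $\varphi$ over $U_d(\F_q)$ is $\EE\varphi+O(C^dq^{-\delta_0d})$.
\end{lemma}

\begin{proof}
Put $a=\lfloor d/8\rfloor$. Let $\mathcal{R}\subset X_d$ be the set where $\Delta(f)$ is divisible by the square of a form of degree $a$. We first bound its dimension.

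At a point $v$, the condition $\ord_v\Delta(f)\geq2m$ has codimension at least $(2m-1)/D$ in the space of jets. Indeed, after removing at most one factor of a uniformizer, $\Delta$ restricts to a primitive polynomial of degree at most $D$ on every line in a general direction. The parameter of the line must then agree with a root to order $(2m-1)/D$. For $v\notin\fn$, the codimension is also at least two. Conditions at different points are independent, and each point outside $\fn$ adds one parameter. So $\mathcal{R}$ has codimension at least $a/2D$. It is a projection of a variety defined by $O(d)$ equations of bounded degree. By B\'ezout's theorem, $|\mathcal{R}(\F_q)|\leq C^dq^{\dim X_d-a/2D}$.

Consider the sum of the M\"obius function over the divisors $\fd$ of degree less than $a$ with $\Delta(f)\equiv0\bmod2\fd$. Outside $\mathcal{R}$, it is the indicator function of $U_d$. On $\mathcal{R}$, it is at most $C^d$ in absolute value, and it is zero if $\Delta(f)=0$. Multiply it by $\varphi$ and average over $X_d(\F_q)$. Each term is exactly a local density, because $2a+2\deg\mathfrak{m}\leq d_-$. The condition at a place $v$ has density $O(q^{-2\deg v})$, so extending the sum to all $\fd$ costs $O(q^{-a/2})$. The completed sum is $\EE\varphi$ times a convergent product of local densities, which is positive for $q\geq C$. We divide by the result for $\varphi=1$.
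\end{proof}

Let $\fD(x)$ be $\prod_{a<b}(x_a-x_b)$ if $G_n=\GL_n$. For $\Or_n$, multiply this by $\prod_{a<b}(1-x_ax_b)$, and for $\Sp_n$, multiply it by $\prod_{a\leq b}(1-x_ax_b)$.

\begin{lemma}\label{lem-euler}
Up to a monomial, $\fD Z_S$ is a power series in the $x_a$ for $a\notin S$, the $x_a^{-1}$ for $a\in S$, and $y,y'$. It converges when the first two kinds of variables are less than $q^{1/6}$ in absolute value and $|y_a|,|y'_a|<1$. On compact subsets, it is bounded independently of $d$.
\end{lemma}

\begin{proof}
Each local factor is holomorphic and bounded on compact subsets of this region, so we may discard finitely many places, among them $\fn$. The remaining factors do not depend on $d$. Call the variables $\zeta_a$, and let $\zeta\geq1$ bound their absolute values. At a place of degree $m$, the factor is
\[
1+q^{-m/2}\sum_am_a(v)\zeta_a^m+q^{-m}\sum_{a\leq b}m_{ab}(v)\zeta_a^m\zeta_b^m+O(q^{-3m/2}\zeta^{3m}).
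\]
Up to sign and an error $O(q^{-m})$, $m_a(v)$ is the average trace of $\cF$ or $\cF^\vee$ on the fiber of $\Omega$ over $v$. In the same way, $m_{ab}(v)$ is the average trace of a tensor product of two such sheaves, or of a symmetric or exterior square. As $m_a(v)=O(q^{-m/2})$, the logarithm of the factor has the same expansion without the constant term. The error terms are summable for $\zeta<q^{1/6}$.

Now sum over the places of degree $m$ and apply the trace formula on $\Omega$. Up to a series converging for $\zeta<q^{1/2}$, the linear terms give the logarithms of the polynomials
\[
\det\left(1-q^{-t-1/2}\zeta_a\Fr\mid H_c^{2t+1}(\Omega;\cF)\right)
\]
or their analogues for $\cF^\vee$. These have no zeros in the open unit disk, and they are inverted only for the variables $y,y'$. Up to a series converging for $\zeta<q^{1/4}$, the quadratic terms give one factor $(1-\zeta_a\zeta_b)^{\pm1}$ for each invariant of the corresponding sheaf. The exponent is negative only if both variables come from the numerator or both come from the denominator. In the first case, the factor is cancelled by $\fD$. In the second case, it is holomorphic in our region.
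\end{proof}

\subsection*{Moments}

\begin{proof}[Proof of Theorem~\ref{thm-mom}]
We multiply both sides by $\fD$ and prove the estimate for $\frac12\leq|x_a|\leq2$ by comparing coefficients. We will choose $\epsilon$ small, and then $\epsilon'$ small in terms of $\epsilon$. Let $b$ denote the total degree in $y,y'$. On both sides, the terms with $b>\epsilon'd$ contribute $O(C^d\beta^{\epsilon'd})$, by the trivial bound for traces and by Lemma~\ref{lem-euler}. So let $b\leq\epsilon'd$.

We say that a monomial $x^\alpha$ lies in the \emph{corner} $S$ if $\alpha_a\leq\epsilon d$ for $a\notin S$ and $\alpha_a\geq N-\epsilon d$ for $a\in S$. By Lemma~\ref{lem-euler}, the terms of the $S$-th summand outside the corner $S$ contribute $O(C^dq^{-\epsilon d/7})$. Only polynomially many coefficients remain, and it suffices to prove a bound $O(C^dq^{-\delta d})$ for each.

\emph{Corners.} We apply the functional equation to $L(x_a)$ for $a\in S$ and expand the Euler products. A coefficient in the corner $S$ becomes $w^{\nu+|S|}$ times a sum of at most $C^dq^{2\kappa\epsilon d}$ terms. Each term is bounded by $C^d$ and depends only on $f$ modulo a divisor of degree at most $2\kappa\epsilon d$.

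If $w^{\nu+|S|}$ is local, Lemma~\ref{lem-sieve} identifies the average with the corresponding coefficient of the $S$-th summand. The error is $O(C^dq^{-\delta_0d/2})$ for $\epsilon$ small.

Suppose that $w^{\nu+|S|}$ is not local. The coefficient is then a bounded combination of traces on summands of $(\det\cH)^{\nu+|S|}\otimes\cH^{\otimes b'}$ with $b'\leq2\kappa\epsilon d$. Each of these summands is of the kind allowed in~\eqref{eq-trace}. Proposition~\ref{prop-rankone} applies with $i=\lfloor\epsilon d\rfloor$, so the average is $O(C^dq^{-\epsilon d/2})$.

\emph{The remaining coefficients.} Here $\epsilon d<\alpha_a<N-\epsilon d$ for some $a$. The polynomial $\fD$ is the Weyl denominator of the Lie algebra which is dual to $G_n$ in $(\Lambda^\bullet V)^{\otimes\kappa}$; see \cite[\S\S3.8 and 4.1]{Howe}. By skew Howe duality and the Weyl character formula, the coefficient of $x^\alpha$ in
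\[
\fD(x)\prod_a\det(1-x_a\gamma\mid V),\qquad\gamma\in G_n,
\]
is zero or, up to sign, an irreducible character. For each $a$, its Young diagram has a column whose length is within $2\kappa$ of $\alpha_a$ or of $n-\alpha_a$. In our case, it therefore has depth at least $\epsilon d-O(1)$.

The factors coming from $\cH^0$ shift $\alpha$ by $O(1)$. Twisting by a power of the determinant does not change the depth. Tensoring with $b$ copies of $V$ or $V^\vee$ changes a highest weight by at most $b$ in $\ell^1$-norm. Hence our coefficient is a combination, with total coefficient $O(C^d)$, of traces on sheaves $\rho(V)$ which are allowed in~\eqref{eq-trace} and satisfy
\[
\depth\rho\geq\epsilon d-b-O(1),\qquad\|\rho\|_r\leq2\kappa r+b.
\]
For $\epsilon'$ small, Theorem~\ref{thm-van} applies to $\rho^\vee$ for all $i\leq\epsilon'd$. The average is thus $O(C^dq^{-\epsilon'd/2})$.

\emph{Division by $\fD$.} The sum over $S$ in the theorem is symmetric in the $x_a$. After multiplication by $\prod x_a^{-N/2}$, it is also invariant under inverting one variable for $\Sp_n$, where $w=1$, and under inverting two variables for $\Or_n$, where $w^2=1$. Its poles are at most simple and lie on the fixed loci of the corresponding reflections, so they cancel.

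The difference of the two sides is therefore holomorphic for $\frac12\leq|x_a|\leq2$. On the tori $|x_a|=2^{\pm a/\kappa}$, the function $|\fD|$ is bounded below. Cauchy's formula now gives the estimate for $|x_a|=1$.
\end{proof}

We spell out the result for Weierstrass equations.

\begin{corollary}\label{cor-ell}
For each $\kappa\geq1$, there are $q_0$ and $\delta>0$ such that the following holds for all $q\geq q_0$ prime to $6$. Let $E_f$ run through the curves $y^2=x^3+f_1x+f_2$, where $f_1,f_2$ are binary forms over $\F_q$ of degrees $4d$ and $6d$ with squarefree discriminant. Then the average of the $\kappa$-th power of the central value $L(E_f,1)$ is
\[
P_\kappa(d)+O(q^{-\delta d}),
\]
where $P_\kappa$ is a polynomial of degree $\kappa(\kappa-1)/2$.
\end{corollary}

\begin{proof}
We take $\ell=2$, so the residual monodromy group has order $6$. The sheaf $\cF$ is symplectic, and $N=12d-4$. Around the divisor where the Weierstrass surface acquires a node, the monodromy of $\cH$ is a reflection. So $w$ is not local, and only the sets $S$ of even size contribute. Quadratic twisting shows that the trace of $\cF$ has mean zero on each fiber of $\Omega$. Hence $Z_\emptyset\prod_{a<b}(1-x_ax_b)$ is an absolutely convergent Euler product near $x=(1,\ldots,1)$, and its value there is positive. The sum over $S$ is the one evaluated for orthogonal families in \cite[\S2.5]{CFKRS}. At this point, it is a polynomial in $N$ of the stated degree.
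\end{proof}

\subsection*{Outlook}
The following questions remain open.
\begin{itemize}
\item[-] Does $H^i(U_d;\rho(V))$ vanish in a linear range for representations of small depth and large size, such as $\Sym^bV$ with $b$ much larger than $d$? This holds for quadratic characters by \cite{MPPRW}. In general, it would give the density of low-lying zeros for test functions whose Fourier support grows with $q$.
\item[-] Is there an analogue of Theorem~\ref{thm-van} for Hurwitz spaces with an arbitrary non-abelian group? Lemma~\ref{lem-lef} still applies. However, the covers are not determined by local data on the branch divisor, so a different notion of level is needed.
\item[-] Can the lower bound on $q$ be made independent of $\kappa$?
\end{itemize}

\end{document}
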